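# Dynamic Minimum Spanning Forest in $O(\log^3 n)$ Amortized Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that maintains the minimum spanning forest of an $n$-vertex graph under edge insertions and deletions in $O(\log^3 n)$ amortized update time. The best previous bound we know of is $O(\log^4 n/\log\log n)$, and the exponent $4$ dates from 1998. The update time drops to $O(\log^2 n)$ if every update is a deletion, a weight increase, or an insertion that leaves the forest unchanged.

The algorithm uses a lazy covering scheme resembling the one that Abboud, Addanki, Grandoni, Panigrahi, and Saha designed for dynamic set cover. With our scheme, passing from the decremental to the fully dynamic problem costs one logarithmic factor instead of two.

## 1 Introduction

When a graph changes one edge at a time, most of an existing solution usually remains valid, and a dynamic algorithm tries to pay only for the rest. The minimum spanning forest (MSF) is one of the oldest test cases for this approach. Basic tools of the area, including topology trees [Fre85] and sparsification [EGIN97], were developed with it in mind.

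In the dynamic MSF problem, we have a weighted simple graph on a fixed set $V$ of $n$ vertices, initially without edges. An update inserts or deletes an edge, and the algorithm must report the resulting changes to the MSF. Insertions alone take $O(\log n)$ time with dynamic trees [ST83]. The hard case is the deletion of a forest edge, after which one must find its *replacement*, the lightest edge that reconnects the two pieces. In the cell-probe model, the problem requires $\Omega(\log n)$ time per update [PD06]. Unless we say otherwise, all update times are amortized.

One line of work seeks worst-case bounds. It leads from $O(\sqrt m)$ time on graphs with $m$ edges [Fre85], through $O(\sqrt n)$ [EGIN97] and $n^{o(1)}$ [NSW17], to the recent polylogarithmic bound of Meierhans, Probst Gutenberg, and Yeh [MPY26]. A second line seeks the smallest amortized bound. Henzinger and King [HK97] obtained $O(n^{1/3}\log n)$ by a reduction to the *decremental* problem, in which edges are only deleted. In 1998, Holm, de Lichtenberg, and Thorup [HDT01] solved the decremental problem in $O(\log^2 n)$ time per edge and derived a fully dynamic bound of $O(\log^4 n)$. Holm, Rotenberg, and Wulff-Nilsen [HRW15] improved this to $O(\log^4 n/\log\log n)$ on the word RAM. Two questions remain:

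- The paper [HDT01] treats connectivity, 2-edge-connectivity, biconnectivity, and MSF. Up to $\log\log n$ factors, the first now takes $O(\log n)$ expected time [HHK+23], and the next two take $O(\log^2 n)$ time [HRT18, HNRS25]. Can the exponent for MSF also be lowered?
- The reduction from the fully dynamic to the decremental problem loses a factor of $\log^2 n$. Is this loss necessary?

### 1.1 Our Results

Our main result answers both questions: **there is a deterministic algorithm for fully dynamic MSF with $O(\log^3 n)$ update time** (Theorem 2). The algorithm is exact, accesses weights only through comparisons, and needs no word-level parallelism. It uses $O(m+n\log^2 n)$ space.

The algorithm rests on an extension of the decremental bound of [HDT01]: **deletions, arbitrary weight increases, and insertions that do not change the forest can all be handled in $O(\log^2 n)$ update time** (Theorem 1 and Corollary 1).

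We do not determine the optimal update time. The gap between $\Omega(\log n)$ and $O(\log^3 n)$ remains open.

### 1.2 Our Techniques

We first recall where the four logarithms come from. The reduction of [HK97, HDT01] spreads the non-forest edges over $O(\log n)$ decremental structures of geometrically increasing size, as in the logarithmic method [BS80]. When a forest edge is deleted, every structure may propose a replacement, and only the lightest proposal wins. A losing edge cannot be put into an existing decremental structure, so it is treated as a new insertion. One deletion thus creates $O(\log n)$ insertions. Each of them takes part in $O(\log n)$ rebuilds and costs $O(\log^2 n)$ per rebuild.

Abboud et al. [AAG+19] make the same passage from decremental to fully dynamic for set cover, and they lose only one logarithm. Their solution is divided into levels and maintained lazily. A deleted pivot continues to cover its elements for a while. A new or displaced element that is *already covered* is attached to an existing level as an *extra* element, without changing the solution. Rebuilds affect only the levels up to a critical one.

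Our scheme for spanning forests resembles theirs. Call an edge *covered* if the forest connects its endpoints by a path of lighter edges. We nest the levels, in the manner of sparsification [EGIN97], so that the input of level $j-1$ includes the forest of level $j$. Suppose level $j$ deletes $e$ and finds the replacement $r$. If level $j-1$ deleted $e$ at once, then $r$ could arrive uncovered and force a rebuild. But while level $j-1$ keeps the deleted edge, $r$ is covered, by the cycle through $e$. We therefore attach $r$ as an extra edge and delete $e$ afterwards. If $r$ loses to a lighter edge, it stays where it was attached. A deletion now costs two operations per level and causes no rebuild.

This plan needs a decremental structure that accepts covered edges, and there are two obstacles. First, the structure of [HDT01] assigns each edge a depth, and its search is correct only if the depths agree with the weights. A new edge placed too shallow may be missed, and one placed too deep may hide a lighter replacement. We record a *weight threshold* for every vertex and depth, from which the correct depth of any covered edge can be read off.

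Second, a small level cannot afford to move all its forest edges through all depths. Earlier algorithms compress the forest around the endpoints of the level's other edges, but our extra edges can land anywhere. We instead start every forest edge at the maximum depth, and impose size bounds only where a threshold has been set.

The nested forests and the search of the smaller side in Section 2 are due to [HDT01]. The thresholds, the covered insertions, and their use across levels are new. In [AAG+19], the decremental work is bounded by choosing pivots at random. Here the smaller-side rule does that job, so no randomness is needed.

## 2 The Decremental Algorithm with Covered Insertions

We identify a graph on $V$ with its edge set and assume $n\ge 2$. Ties between weights are broken by insertion time, so the weights $w(\cdot)$ are distinct. In this section, parallel edges are allowed and the number of edges is polynomial in $n$.

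A forest $F$ *covers* an edge $g\notin F$ if it joins the endpoints of $g$ by a path of edges lighter than $g$. We call this *the path of $g$*. For $g\in F$, the path of $g$ is $g$ itself. We use four standard facts.

- **(F1)** A forest $F\subseteq H$ equals $\mathrm{MSF}(H)$ if and only if it covers every edge of $H\setminus F$.
- **(F2)** If $e\in F=\mathrm{MSF}(H)$, then $\mathrm{MSF}(H-e)$ consists of $F-e$ and the lightest edge of $H-e$ joining two trees of $F-e$, if there is one.
- **(F3)** $\mathrm{MSF}(A\cup B)=\mathrm{MSF}(\mathrm{MSF}(A)\cup B)$.
- **(F4)** If $H$ joins the endpoints of $g\notin H$ by a path of edges lighter than $g$, then $\mathrm{MSF}(H)$ covers $g$.

The structure maintains a graph $H$, initially empty, together with $F=\mathrm{MSF}(H)$ and $X=H\setminus F$. It supports three operations.

- $\mathrm{Attach}(g)$ adds to $H$ a new edge $g$ that is covered by $F$.
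- $\mathrm{Delete}(e)$ removes $e$ from $H$ and returns its replacement, if any.
- $\mathrm{Rebuild}(Y)$, for any set $Y$ of new edges, replaces $H$ by $\mathrm{MSF}(H\cup Y)$ and returns the discarded edges of $H\cup Y$.

### 2.1 The Algorithm

Let $D=\lfloor\log_2 n\rfloor$. We maintain forests on $V$,
$$F=T_0\supseteq T_1\supseteq\dots\supseteq T_D,$$
and, for each vertex $x$, thresholds
$$+\infty=\tau_0(x)\ge\tau_1(x)\ge\dots\ge\tau_D(x)\ge-\infty .$$
An *$i$-part* is the vertex set of a tree of $T_i$. Initially, $\tau_i\equiv-\infty$ for all $i\ge1$.

**Invariant 1.** *The forests and thresholds are ordered as above, and every $i$-part $P$ satisfies the following.*

- *(a) All vertices of $P$ have the same value of $\tau_i$, denoted $\tau_i(P)$.*
- *(b) Every edge of $F\setminus T_i$ with an endpoint in $P$ has weight at least $\tau_i(P)$.*
- *(c) If $\tau_i(P)>-\infty$, then $|P|\le n/2^i$.*

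The invariant does not mention $X$, so attaching a covered edge cannot violate it.

**Lemma 1.** *Assume Invariant 1. Let $g$ belong to $F$ or be covered by $F$, and let $z$ be a vertex on its path. If $w(g)<\tau_i(z)$, then the whole path lies in the tree of $T_i$ that contains $z$.*

*Proof.* Walk along the path from $z$ in either direction. The first edge outside $T_i$ would have an endpoint in the $i$-part of $z$ and weight at most $w(g)<\tau_i(z)$. This contradicts (b). ∎

We define the *depth* of such an edge as
$$d(g)=\max\{i: w(g)<\tau_i(z)\}.$$
By Lemma 1 and (a), the value is the same for every vertex $z$ on the path of $g$. Each edge of $X$ is *filed* under one index in $\{0,\dots,D\}$.

**Invariant 2.** *Every edge $g\in X$ is filed under $d(g)$.*

A *promotion* either refiles an edge from $i$ to $i+1$, or adds an edge of $T_i\setminus T_{i+1}$ to $T_{i+1}$.

**The Raise subroutine.** $\mathrm{Raise}(i,A,\theta)$ takes an index $i<D$, an $i$-part $A$, and a value $\theta$. It sets $\tau_{i+1}(x)\leftarrow\max\{\tau_{i+1}(x),\theta\}$ for all $x\in A$. It then promotes every edge of $T_i\setminus T_{i+1}$ that lies inside $A$ and has weight less than $\theta$.

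**Attaching a covered edge.** We compute $d(g)$ from the thresholds of one endpoint of $g$, add $g$ to $X$, and file it under $d(g)$.

**Deleting an edge.** An edge of $X$ is simply removed. For $e=uv\in F$, we record $k=d(e)$ and $t_i=\tau_i(u)$ for all $i$, and perform four steps.

1. *Cutting step.* Remove $e$ from every $T_i$ that contains it. For $i\le k$, let $A_i$ be the smaller of the two $i$-parts that now contain $u$ and $v$, breaking ties arbitrarily. Call an edge of $X$ *crossing* if it joins two trees of $F-e$.

2. *Search step.* Run rounds $i=k,k-1,\dots,0$. In round $i$, repeatedly take the lightest edge that is filed under $i$ and has an endpoint in $A_i$, until none is left.
   - If the edge is not crossing, promote it.
   - If it is crossing, call it $r$, set $p=i$ and $\rho=w(r)$, and end the search.

   If no round finds a crossing edge, set $p=0$ and $\rho=+\infty$.

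3. *Raising step.* For $i=k,k-1,\dots,p$, call $\mathrm{Raise}(i,A_i,\theta_i)$ with $\theta_i=\min\{\rho,t_i\}$.

4. *Linking step.* If $r$ was found, remove it from $X$, add it to $T_0,\dots,T_p$, and return it.

Let $i\le k$. By Lemma 1, $u$ and $v$ were in the same $i$-part before the deletion, and its threshold exceeded $w(e)$. By (c), that part had between $2$ and $n/2^i$ vertices. Hence
$$i<D\quad\text{and}\quad |A_i|\le n/2^{i+1}\qquad\text{for all } i\le k. \tag{1}$$
In particular, no edge is promoted beyond $D$.

**Rebuilding.** We discard all edges of $X$. We promote forest edges until $T_0=\dots=T_D$, and reset $\tau_i\equiv-\infty$ for $i\ge1$. We then add the edges of $Y$ to $F$ one at a time. Whenever an edge closes a cycle, we discard the heaviest edge of that cycle. Each change to $F$ is applied to all the $T_i$.

We prove the following bounds in Section 4.

**Lemma 2.** *A promotion takes $O(\log n)$ time. Apart from promotions, Attach and Delete take $O(\log^2 n)$ time, and $\mathrm{Rebuild}(Y)$ takes $O((|X|+|Y|+1)\log^2 n)$ time. The structure uses $O(|X|+n\log n)$ space and can be initialized in $O(n\log n)$ time.*

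### 2.2 Analysis of Correctness

**Lemma 3.** *If $|A|\le n/2^{i+1}$ and $\theta\le\tau_i(A)$, then $\mathrm{Raise}(i,A,\theta)$ preserves Invariant 1.*

*Proof.* Only $T_{i+1}$ and $\tau_{i+1}$ change. The forests remain nested because only edges of $T_i$ are added. The thresholds remain ordered because $\theta\le\tau_i(A)$. Every $(i+1)$-part is contained in $A$ or disjoint from it, and parts of the second kind are unaffected. We check those of the first kind.

For (a), the new $\tau_{i+1}$ is constant on each old part. A promoted edge $g$ joins two old parts whose thresholds were at most $w(g)<\theta$, by (b). Both thresholds therefore become $\theta$.

For (b), let $g\in F$ have an endpoint $x\in A$ and lie outside the new $T_{i+1}$. Its weight is at least the old $\tau_{i+1}(x)$, so it remains to show $w(g)\ge\theta$. If $g\in T_i$, this holds because $g$ was not promoted. If $g\notin T_i$, then (b) at index $i$ gives $w(g)\ge\tau_i(A)\ge\theta$.

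For (c), the part has at most $|A|\le n/2^{i+1}$ vertices. ∎

In the next two proofs, *old* refers to the state before the operation.

**Lemma 4.** *Suppose both invariants hold when $e\in F$ is deleted. If a crossing edge exists, the search finds the lightest one, and its old depth is $p$. In all cases, for $p\le i\le k$, round $i$ promotes exactly those edges of $X$ that have old depth $i$, an endpoint in $A_i$, and weight less than $\theta_i$.*

*Proof.* The rounds run in decreasing order, and promotions increase indices. So the edges filed under $i$ at the start of round $i$ are exactly those of old depth $i$.

The old path of a crossing edge $g$ contains $e$, and hence $u$. Therefore $w(g)>w(e)$ and
$$d(g)=\max\{i:w(g)<t_i\}\le k.$$
It follows that the lightest crossing edge $r^*$ has the largest depth $p^*$ among crossing edges. No round $i>p^*$ meets a crossing edge. By Lemma 1, the old path of $r^*$ lies in the old $T_{p^*}$. Since that path contains $e$, one endpoint of $r^*$ is in $A_{p^*}$. Round $p^*$ examines edges in increasing order of weight, so it stops at $r^*$.

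For the last claim, an edge of old depth $i$ with an endpoint in $A_i$ has weight less than $t_i$. A round that finds no crossing edge promotes all such edges. In that round $\theta_i=t_i$, because either $\rho=+\infty$ or $i>d(r)$. The round that finds $r$ promotes those lighter than $r$, and there $\theta_p=\rho$. ∎

**Lemma 5.** *Every operation preserves $F=\mathrm{MSF}(H)$ and both invariants.*

*Proof.* For Attach, and for the deletion of an edge of $X$, the forests and thresholds do not change, and the claim follows from (F1).

Rebuild computes the correct forest by (F3). It ends with $X=\emptyset$, with all $T_i$ equal, and with $\tau_i\equiv-\infty$ for $i\ge 1$. Both invariants hold in this state.

Now consider the deletion of $e\in F$. The new forest is correct by Lemma 4 and (F2).

*Invariant 1.* The cutting step only splits parts and adds no edge to any $F\setminus T_i$. So the invariant holds for the forest $F-e$.

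When $\mathrm{Raise}(i,A_i,\theta_i)$ is called, the earlier calls have changed only indices $i+2$ and above. Thus $A_i$ is still an $i$-part, with threshold $t_i\ge\theta_i$. By (1) and Lemma 3, the call preserves the invariant.

It remains to check the linking step. For $i\le p$, the raising step changed neither $T_i$ nor $\tau_i$. The old path of $r$ contains $e$ and, by Lemma 1, lies in the old $T_i$. Adding $r$ therefore restores the old $i$-parts and the old set $F\setminus T_i$.

For $i>p$, the only new requirement is that $\tau_i\le\rho$ at both endpoints of $r$. This held before the deletion, since $r$ had depth $p$. It still holds, since every call to Raise used a value of at most $\rho$.

*Invariant 2.* Let $g$ remain in $X$, and let $i$ be its old depth. The new forest covers $g$ and satisfies Invariant 1, so we may compute the new depth of $g$ at either endpoint $x$. If $g$ was promoted, we choose $x\in A_i$. Thresholds have not decreased, so the new depth is at least $i$.

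Let $j\ge i+2$. If $\tau_j(x)$ changed, then $x\in A_{j-1}$ and the new value is $\theta_{j-1}\le t_{j-1}$. Here $t_{j-1}$ equals the old $\tau_{j-1}(x)$, which is at most $w(g)$ because $j-1>i$. So the new depth is at most $i+1$.

Finally, the new $\tau_{i+1}(x)$ exceeds $w(g)$ exactly when $p\le i\le k$, $x\in A_i$, and $w(g)<\theta_i$. By Lemma 4 and the choice of $x$, this happens exactly when $g$ was promoted. ∎

### 2.3 Analysis of the Amortized Update Time

**Lemma 6.** *A sequence of operations with $a$ calls to Attach makes at most $aD$ promotions.*

*Proof.* Let the *rank* of an edge of $X$ be the index under which it is filed. Let the rank of $g\in F$ be the largest $i$ with $g\in T_i$. A promotion increases one rank by one.

Nothing else changes the rank of an edge while it stays in $H$. In particular, a replacement has rank $p$ both before and after the linking step, and no edge moves from $F$ to $X$ without leaving $H$.

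An edge that enters $H$ through Rebuild has rank $D$, so it is not promoted during that stay. An edge that enters through Attach is promoted at most $D$ times before it leaves. ∎

Every edge that Rebuild discards from $X$ was put there by its own call to Attach. We charge the term $|X|$ in Lemma 2 to those calls. Lemmas 2, 5, and 6 then give the result of this section.

**Theorem 1.** *There is a deterministic data structure that, starting from the empty graph, supports Attach and Delete in $O(\log^2 n)$ amortized time and $\mathrm{Rebuild}(Y)$ in $O((|Y|+1)\log^2 n)$ amortized time.*

**Corollary 1.** *Given a graph with $m$ edges, its MSF can be maintained in $O(n\log n+(m+t)\log^2 n)$ total time over $t$ updates, each of which is a deletion, a weight increase, or an insertion that leaves the MSF unchanged.*

*Proof.* Call Rebuild on the initial edges and attach the discarded ones. An inserted edge that leaves the MSF unchanged is covered, by (F1). To increase the weight of $g$, attach a parallel copy with the new weight and then delete $g$. The copy is covered by (F4). ∎

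## 3 The Fully Dynamic Algorithm

We now allow arbitrary insertions. Let $E$ be the current edge set, and let $L=\lceil2\log_2 n\rceil$.

### 3.1 The Algorithm

There are levels $0,\dots,L$. Each edge of $E$ has one *home level*, and $N_j$ denotes the set of edges whose home is $j$. Level $j$ runs its own copy of the structure of Theorem 1, with graph $H_j$ and forest $F_j=\mathrm{MSF}(H_j)$. We set $F_{L+1}=\emptyset$.

**Invariant 3.** *For every level $j$, we have $|N_j|\le2^j$ and $H_j=F_{j+1}\cup N_j$.*

By (F3) and downward induction on $j$, this invariant implies
$$H_j\subseteq N_j\cup\dots\cup N_L\quad\text{and}\quad F_j=\mathrm{MSF}(N_j\cup\dots\cup N_L). \tag{2}$$
In particular, $F_0=\mathrm{MSF}(E)$. The algorithm reports the changes to $F_0$.

**Insertion of an edge $e$.** For $0\le j\le L+1$, let
$$Y_j=\{e\}\cup N_0\cup\dots\cup N_{j-1},$$
where the sets $N_i$ are taken before the update. The *critical level* is the smallest $\ell$ with $|Y_{\ell+1}|\le2^\ell$. It exists because $|Y_{L+1}|\le n^2\le2^L$. We perform three steps.

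1. For every $j\le\ell$, call $\mathrm{Rebuild}(Y_j)$ at level $j$.
2. At level $\ell$ only, attach all the edges that its Rebuild discarded.
3. Set $N_\ell\leftarrow Y_{\ell+1}$, and set $N_j\leftarrow\emptyset$ for $j<\ell$.

**Deletion of an edge $e$.** Let $h$ be the home of $e$. We remove $e$ from $N_h$ and call $\mathrm{Delete}(e)$ at level $h$. Whenever such a call at a level $j>0$ removes $e$ from $F_j$, we continue at level $j-1$ as follows.

1. If level $j$ returned a replacement $r$, call $\mathrm{Attach}(r)$ at level $j-1$.
2. Then call $\mathrm{Delete}(e)$ at level $j-1$.

We stop after level $0$, or at the first level where $e$ is not a forest edge. The edge $r$ in step 1 is an *extra* edge of level $j-1$. It keeps its home and does not count towards $|N_{j-1}|$.

### 3.2 Analysis of Correctness

**Lemma 7.** *An insertion makes only valid calls and preserves Invariant 3.*

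*Proof.* Let $F^*=\mathrm{MSF}(E+e)$ and $j\le\ell$. By (2), $Y_j$ is disjoint from $H_j$. By (2) and (F3),
$$\mathrm{MSF}(H_j\cup Y_j)=\mathrm{MSF}(F_j\cup Y_j)=\mathrm{MSF}(N_j\cup\dots\cup N_L\cup Y_j)=F^*.$$
After step 1, therefore, $H_j=F_j=F^*$ for all $j\le\ell$.

The edges discarded at level $\ell$ are covered by $F^*$, by (F1), so they may be attached. Afterwards, the graph at level $\ell$ is the old $H_\ell$ together with $Y_\ell$. This equals $F_{\ell+1}\cup Y_{\ell+1}$, as required, and $|Y_{\ell+1}|\le 2^\ell$.

For $j<\ell$, we have $H_j=F^*=F_{j+1}$ and $N_j=\emptyset$. The levels above $\ell$ do not change. ∎

**Lemma 8.** *A deletion makes only valid calls and preserves Invariant 3.*

*Proof.* By (2), the levels above $h$ do not contain $e$. At level $h$, both $H_h$ and $N_h$ lose $e$.

Suppose the call at level $j>0$ removes $e$ from $F_j$. Level $j-1$ has not been touched yet, so $H_{j-1}$ contains the whole old forest $F_j$, including $e$.

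If there is a replacement $r$, it was not in the old $F_j$, and its home is at least $j$. Hence $r\notin H_{j-1}$. By (F1), the old $F_j$ covers $r$. By (F4), $F_{j-1}$ also covers $r$, so $\mathrm{Attach}(r)$ is valid. The calls at level $j-1$ then change $H_{j-1}$ in exactly the way that $F_j$ changed, which restores $H_{j-1}=F_j\cup N_{j-1}$.

If instead $e$ was not in $F_j$, then $F_j$ does not change, and the invariant continues to hold at all lower levels. ∎

### 3.3 Analysis of the Amortized Update Time

Let the *size* of a call be $1$ for Attach and Delete, and $|Y|+1$ for $\mathrm{Rebuild}(Y)$.

**Lemma 9.** *The calls made during the first $t$ updates have total size $O(t\log n)$.*

*Proof.* A deletion makes at most two calls per level, each of size $1$.

Consider an insertion with critical level $\ell$. Since $|Y_j|\le1+\sum_{i<j}2^i=2^j$, its Rebuild calls have total size $O(2^\ell)$.

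The new $H_\ell$ has at most $|F_{\ell+1}|+2^\ell$ edges. It contains the forest $F_{\ell+1}$, so its spanning forest has at least $|F_{\ell+1}|$ edges. Hence at most $2^\ell$ edges are attached in step 2.

On the other hand, $|Y_\ell|>2^{\ell-1}$. This is clear for $\ell=0$, and otherwise follows from the minimality of $\ell$. We can therefore charge the insertion to the edges of $Y_\ell$, at $O(1)$ each. Each of these edges is new or moves to a strictly higher home. Homes never decrease, so an edge is charged at most $L+1$ times between its insertion and its deletion. ∎

By Theorem 1, each unit of size costs $O(\log^2 n)$ amortized time. Section 4.2 bounds the remaining bookkeeping and the space. Together with Lemmas 7 to 9, this proves our main result.

**Theorem 2.** *There is a deterministic algorithm that, after $O(n\log^2 n)$ initialization time, maintains the minimum spanning forest of an initially empty $n$-vertex graph over any $t$ edge insertions and deletions in $O(t\log^3 n)$ total time. It uses $O(m+n\log^2 n)$ space, where $m$ is the current number of edges.*

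## 4 Implementation Details and Running Time

We use two standard linear-space representations of a forest on $n$ vertices.

- *Dynamic trees* [ST83] support linking, cutting, connectivity queries, and finding the heaviest edge on a path, each in $O(\log n)$ time.
- *Euler tour trees* [HK99, Tar97] store each component as a balanced search tree, with one leaf per vertex and two per edge. A link or cut consists of $O(1)$ splits and concatenations and takes $O(\log n)$ time. In the same time, one can find the component of a vertex, find its size, change a key stored at a vertex, or find the minimum key in a component.

### 4.1 Decremental Algorithm

**Forests and edges.** We keep each $T_i$ in Euler tour trees, and we also keep $F$ in dynamic trees. For every vertex $x$ and index $i$, we keep two search trees ordered by weight. One holds the edges at $x$ that are filed under $i$. The other, for $i<D$, holds the edges at $x$ that belong to $T_i\setminus T_{i+1}$.

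The minima of these two trees serve as two separate keys of $x$ in the Euler tour tree for $T_i$. Thus the lightest edge of either kind with an endpoint in a given $i$-part can be found in $O(\log n)$ time. We also keep $F\setminus T_D$ in a doubly linked list.

**Thresholds.** For $i<D$, we store $\tau_{i+1}$ in the Euler tour trees for $T_i$. Every node carries a tag, initially $-\infty$. The value $\tau_{i+1}(x)$ is the largest tag on the path from the leaf of $x$ to the root, so it can be read in $O(\log n)$ time. Raising $\tau_{i+1}$ on an entire $i$-part changes only the tag at the root.

A split or concatenation changes the descendants of $O(\log n)$ nodes, and this set of nodes is closed under taking ancestors. Before restructuring, we visit these nodes from the top down. At each one, we raise the tags of its children to at least its own tag, and then reset its tag to $-\infty$. This preserves all thresholds and takes $O(\log n)$ time.

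Each tag also records how many rebuilds had taken place when it was written. A tag written before the latest rebuild is read as $-\infty$. Rebuild can therefore reset all thresholds by incrementing a counter.

*Proof of Lemma 2.* A promotion updates $O(1)$ search trees and keys and performs at most one link. It takes $O(\log n)$ time.

Attach reads $D$ thresholds and files one edge. Delete reads $D$ thresholds and performs $O(D)$ cuts, links, and size queries. Every round of the search, and every call to Raise, takes $O(\log n)$ time for each edge it examines. This includes the crossing test, which is a connectivity query in $T_0$. Within a round or a call, every examined edge except possibly the last is promoted. The time not charged to promotions is therefore $O(D\log n)$.

Rebuild spends $O(\log n)$ time per edge of $X$, and it finds the edges to promote in the list of $F\setminus T_D$. Each edge of $Y$ requires $O(1)$ dynamic tree operations and $O(D)$ links and cuts.

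The forests take $O(nD)$ space and initialization time, and each edge of $X$ takes $O(1)$ further space. ∎

### 4.2 Fully Dynamic Algorithm

We store each $N_j$ as a doubly linked list with a size counter. The critical level $\ell$ is found in $O(L)$ time. Listing $Y_0,\dots,Y_\ell$ and updating the homes takes $O(2^\ell)$ time, which the charge in Lemma 9 pays for.

By Invariant 3, the levels containing a given edge form an interval whose top is its home. The edge is a forest edge at all of these levels, except possibly the lowest. We link its records across the interval, so a deletion finds each record in $O(1)$ time.

It also follows that each edge is a non-forest edge at no more than one level. Summing the bounds of Lemma 2 over the $L+1$ levels gives $O(m+n\log^2 n)$ space and $O(n\log^2 n)$ initialization time. This completes the proof of Theorem 2.
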